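\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\depth}{\mathrm{depth}}
\newcommand{\Reduce}{\mathrm{Reduce}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newenvironment{reminder}[1]{\medskip\noindent\textbf{Reminder of #1.}\ \itshape}{\par\medskip}

\title{Tight Bounds for Node and Edge Depth-Robust Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A directed acyclic graph (DAG) is $(e,d)$-depth-robust if a path of length $d$ survives every deletion of at most $e$ nodes. By a lemma of Valiant, a constant indegree DAG on $N$ nodes can be $(e,N/2^i)$-depth-robust only if $e=O(Ni/\log N)$. Blocki and Cinkoske gave a reduction from edge to node depth-robustness, used it to reach $d=N/(\log N)^{1+\log\log N}$ at $e=\Theta(N\log\log N/\log N)$, and asked whether Valiant's bound can be matched. We construct an explicit DAG of indegree two that matches it for all $i$ simultaneously. We also find the leading constant: for fixed indegree $\Delta\ge2$, and for $d=o(N)$ with $d=N^{1-o(1)}$, the largest achievable $e$ is
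\[
(1+o(1))\,\frac{\Delta-1}{2}\cdot\frac{N\log(N/d)}{\log N}.
\]
When a fraction $\alpha\le 1/2$ of the edges may be deleted, the best achievable depth is $N^{1-2\alpha+o(1)}$. The proofs combine an inequality on inversions weighted by inverse distance with an asymptotically lossless edge to node reduction. As applications, we show that DRSample matches Valiant's bound up to constant factors, and we give explicit indegree two graphs with cumulative pebbling complexity $\Omega(N^2\log\log N/\log N)$, which is optimal.
\end{abstract}

\section{Introduction}

Let $G$ be a directed acyclic graph (DAG). The length of a directed path is its number of nodes, and $\depth(G)$ is the largest length of a path in $G$. We call $G$ \emph{$(e,d)$-depth-robust} if $\depth(G-S)\ge d$ for every set $S$ of at most $e$ nodes, and \emph{$(e,d)$-reducible} otherwise. Deleting edges instead of nodes gives the notions \emph{$(e,d)$-edge-depth-robust} and \emph{$(e,d)$-edge-reducible}. Depth-robust graphs of small indegree underlie proofs of sequential work~\cite{MMV13}, proofs of space~\cite{DFKP15} and data-independent memory-hard functions (iMHFs)~\cite{AB16,ABP17}. We write $\log$ for the binary logarithm.

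The basic obstruction is due to Valiant~\cite{Val77}. If a DAG has $m$ edges and depth at most $2^L$, then for each integer $0\le i\le L$ its depth can be brought down to $2^{L-i}$ by deleting at most $im/L$ edges. Thus an $(e,d)$-edge-depth-robust DAG with $n$ nodes and $m\ge e$ edges satisfies
\begin{equation}\label{eq:valiant}
d\le 4n^{1-e/m},
\end{equation}
and a constant indegree DAG on $N$ nodes is $(O(Ni/\log N),N/2^i)$-reducible. Matching constructions are known at the two ends of the range. Building on Erd\H{o}s, Graham and Szemer\'edi~\cite{EGS75}, Alwen, Blocki and Pietrzak~\cite{ABP17} achieved $e=\Omega(N/\log N)$ and $d=\Omega(N)$; see~\cite{ABH17} for a practical construction and~\cite{BCLS22} for an explicit one. Schnitger~\cite{Sch83} achieved $e=\Omega(N)$ and $d=N^{1-\eps}$.

For the values in between, Blocki and Cinkoske~\cite{BC21} showed how to turn an $(e,d)$-edge-depth-robust DAG with $m$ edges into an $(e/2,d)$-depth-robust DAG of constant indegree on $O(m)$ nodes. Applied to a graph of Schnitger, this gives $d=N/(\log N)^{1+\log\log N}$ at $e=\Theta(N\log\log N/\log N)$, where Valiant's lemma allows $d=N/\log N$. Blocki and Smearsoll~\cite{BS26} recently gave an explicit transformation with much smaller concrete overhead.

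The problem posed in~\cite{BC21} is to find constant indegree $(c_1Ni/\log N,\,c_2N/2^i)$-depth-robust graphs for $\omega(1)\le i\le o(\log N)$. The case $i=\Theta(\log\log N)$ matters most. By work of Blocki et al.~\cite{BHK19}, it would close the gap between the lower bound $\Omega(N^2/\log N)$~\cite{ABP17} and the upper bound $O(N^2\log\log N/\log N)$~\cite{AB16} on the best cumulative pebbling complexity of a constant indegree DAG.

\subsection{Contributions}

We solve this problem, and we determine the leading constant in the trade-off for every fixed indegree.

\begin{theorem}[Main Theorem]\label{thm:main}
For every integer $\Delta\ge2$ and every $\eps\in(0,1)$ there is $c>0$ such that the following hold for all sufficiently large $N$.
\begin{enumerate}[(a)]
\item Some DAG with $N$ nodes and indegree at most $\Delta$ is $\bigl(e,\ cN^{1-\frac{(2+\eps)e}{(\Delta-1)N}}\bigr)$-depth-robust for all $e\le cN$ simultaneously.
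\item Every DAG with $N$ nodes and indegree at most $\Delta$ is $\bigl(e,\ c^{-1}N^{1-\frac{(2-\eps)e}{(\Delta-1)N}}\bigr)$-reducible for all $e\le N/2$.
\end{enumerate}
\end{theorem}

Solving for $e$ gives the formula in the abstract. For example, for large $N$ there are $(N\log\log N/\log N,\ N/\log N)$-depth-robust graphs of indegree four, and none of indegree two.

The graphs in part (a) come from a probabilistic argument. If we give up the leading constant, an explicit graph covers the whole range.

\begin{theorem}\label{thm:explicit}
There are constants $c>0$ and $C\ge 2$ such that, for all sufficiently large $N$, one can construct in deterministic time $\mathrm{poly}(N)$ a DAG with $N$ nodes and indegree two that is $(e,\,cN^{1-Ce/N})$-depth-robust for all $e\le N/2$. In particular, it is $\bigl(\frac{Ni}{C\log N},\frac{cN}{2^i}\bigr)$-depth-robust for all $0\le i\le\log N$.
\end{theorem}

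For edge deletions we obtain the leading constant over the whole range. The term $e/m$ in~\eqref{eq:valiant} is off by exactly a factor of two.

\begin{theorem}\label{thm:edge}
For every $\eps\in(0,1)$ there is $c>0$ such that the following hold for all sufficiently large $n$.
\begin{enumerate}[(a)]
\item Some DAG with $n$ nodes and $m=O(n\log n)$ edges is $(e,\,cn^{1-(2+\eps)e/m})$-edge-depth-robust for all $e$.
\item Every DAG with $n$ nodes and $m\ge1$ edges is $(e,\,c^{-1}n^{1-(2-\eps)e/m})$-edge-reducible for all $e\le m/2$.
\end{enumerate}
\end{theorem}

Intuitively, a shallow DAG on $[n]$ gives a labeling $f$ with few values that increases along every edge. Charge $1/(v-u)$ for each pair $u<v$ with $f(u)\ge f(v)$. A random binary search tree shows that a labeling with $d$ values has total charge at least $\frac n2\ln(n/d)$. If each edge $(u,v)$ is present with probability $1/(v-u)$, we show that an attacker who sees the graph must still delete about one edge per unit of charge. This proves Theorem~\ref{thm:edge}(a).

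To pass to node deletions we replace each node by a metanode, as in~\cite{BC21}. Our metanodes have two further properties. Their depth is linear in their size and decays only polynomially with the number of deletions. Also, many edges can share one input or output, so the metanodes take up only a small fraction of the final graph.

Section~\ref{sec:apps} gives two applications. The random graph DRSample~\cite{ABH17} achieves the bound of Theorem~\ref{thm:explicit}, and the best cumulative pebbling complexity at constant indegree is $\Theta(N^2\log\log N/\log N)$.

Our results are asymptotic, and we make no claim about practical parameters. When $\Delta$ and $e/N$ are both fixed, we do not determine the exact exponent of the best depth; the two sides of Theorem~\ref{thm:main} meet as $e/N\to0$.

\section{Edge to Node Depth-Robustness}

In this section we prove Theorem~\ref{thm:main}(a), assuming a bound for random graphs that we establish in Section~\ref{sec:harmonic}. In a DAG on $[n]$ every edge $(u,v)$ has $u<v$. Auxiliary graphs may have parallel edges, which count as distinct. The graphs that we construct for Theorems~\ref{thm:main}--\ref{thm:edge} have none.

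\begin{definition}[Harmonic DAG]
A random DAG on $[n]$ is \emph{harmonic with rate $p>0$} if it is generated by finitely many independent trials with the following properties. Each trial belongs to a node $v$, and yields either nothing or one edge entering $v$. For all $u<v$, the expected number of trials that yield $(u,v)$ is at least $p/(v-u)$.
\end{definition}

\begin{theorem}[Key Building Block]\label{thm:key}
For every $\theta\in(0,1)$ there is a constant $K_\theta$ with the following property. If $G$ is a harmonic DAG on $[n]$ with rate $p$, then with probability at least $1-2^{-n}$, every set $T$ of at most $\theta^2n$ nodes and every set $F$ of edges satisfy
\begin{equation}\label{eq:key}
\depth(G-T-F)\ \ge\ (1-\theta)^2\,n\,\exp\left(-\frac{2|F|+K_\theta n}{(1-\theta)^4\,pn}\right).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:base}
For every $\theta\in(0,1)$ and all sufficiently large $n$ there is a DAG on $[n]$, without parallel edges, that has $m\le(1+\theta)n\ln n$ edges and satisfies~\eqref{eq:key} with $p=1$ for all such $T$ and $F$.
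\end{corollary}
\begin{proof}
Include each edge $(u,v)$ independently with probability $1/(v-u)$. Then $\E[m]=\sum_{j=1}^{n-1}(n-j)/j\le n\ln n$. By Markov's inequality the bound on $m$ holds with probability at least $\theta/(1+\theta)$, which exceeds $2^{-n}$ for large $n$.
\end{proof}

Theorem~\ref{thm:edge}(a) follows at once: take $T=\emptyset$, use $1/n\le(1+\theta)(\ln n)/m$, and choose $\theta$ with $2(1+\theta)/(1-\theta)^4\le2+\eps$.

\subsection{Reduction Definition}

A \emph{$k$-superconcentrator} is a DAG with $k$ designated sources (inputs) and $k$ designated sinks (outputs) in which, for every $r\le k$, any $r$ inputs are joined to any $r$ outputs by $r$ node-disjoint paths. Gabber and Galil~\cite{GG81} construct such graphs explicitly with $O(k)$ edges. Replacing the edges that enter each node by a binary tree gives an explicit $k$-superconcentrator $SC_k$ with $O(k)$ nodes and indegree at most two.

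\begin{construction}[$M_{k,\ell}$]
Let $k,\ell\ge1$. A \emph{branch} consists of two copies of $SC_k$ and $k$ \emph{wires}. Wire $i$ is a path through $\lceil \ell/i^2\rceil$ new nodes from output $i$ of the first copy to input $i$ of the second.

The graph $M_{k,\ell}$ consists of two disjoint branches, $k$ new inputs and $k$ new outputs. In each branch, the $i$th new input has an edge to input $i$ of the first copy, and output $i$ of the second copy has an edge to the $i$th new output. We call the new inputs and outputs \emph{ports}.
\end{construction}

The graph $M_{k,\ell}$ has indegree two. It has $O(k+\ell)$ nodes, since $\sum_i i^{-2}$ converges. The device of placing several copies of a graph between common ports is taken from~\cite{BC21}.

\begin{construction}[$\Reduce$]\label{con:reduce}
Let $G$ be a DAG on $[n]$ with $m$ edges, and let $\Delta\ge2$ and $\ell,k_1,\dots,k_n\ge1$ be integers. The \emph{metanode} $M_v$ of a node $v$ is a copy of $M_{k_v,\ell}$. A \emph{port assignment} gives each edge $(u,v)$ of $G$ an output of $M_u$ and an input of $M_v$. Different edges may receive the same port.

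Given an assignment, let $G^*$ consist of the disjoint metanodes and, for each edge of $G$, an edge from its output to its input. Now consider each input $x$ that receives $t\ge1$ edges in $G^*$. Add a path of $\lceil t/(\Delta-1)\rceil$ new nodes, called \emph{collectors}, and an edge from the last of them to $x$. Redirect the $t$ edges to these collectors, at most $\Delta-1$ to each. The resulting DAG is $G'=\Reduce(G)$.
\end{construction}

Collecting edges along a path is the indegree reduction of~\cite{ABP17}. The graph $G'$ has indegree at most $\Delta$, and
\begin{equation}\label{eq:size}
|V(G')|\le \frac{m}{\Delta-1}+O\Bigl(\sum_v(k_v+\ell)\Bigr).
\end{equation}
For a set $D$ of ports, let $E(D)$ be the set of edges of $G$ that are assigned at least one port in $D$.

\subsection{Proof of Main Theorem}

We first convert deleted nodes into deleted ports.

\begin{lemma}\label{lem:reduce}
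Let $S\subseteq V(G')$, and let $r_v$ be the number of nodes of $S$ that lie in $M_v$ or among the collectors of its inputs. There is a set $D$ of ports, containing at most $r_v$ ports of each $M_v$, such that every path $v_1,\dots,v_d$ in $G-E(D)$ with $d\ge2$ satisfies
\[
\depth(G'-S)\ \ge\ d+\sum_{j=2}^{d-1}\frac{\ell}{(r_{v_j}+1)^2}.
\]
\end{lemma}

\begin{proof}
Obtain $S^*\subseteq V(G^*)$ from $S$ by replacing each collector with the input that it feeds. Every path in $G^*-S^*$ lifts to a path in $G'-S$ that is at least as long. Let $h(x)$ be the largest length of a path ending at $x$ in $G^*-S^*$.

Fix $v$. Choose a branch of $M_v$ that contains the fewest nodes of $S^*$, say $q$ of them. Put into $D$ the ports of $M_v$ that lie in $S^*$. Add $q$ surviving inputs with the largest values of $h$, and $q$ surviving outputs with the smallest values of $h$, taking all of them if fewer survive. The two branches together contain at least $2q$ nodes of $S^*$, so we have chosen at most $r_v$ ports.

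Suppose that $M_v$ has an input $x\notin D$ and an output $y\notin D$. Let $X$ consist of $x$ and the $q$ added inputs, and let $Y$ consist of $y$ and the $q$ added outputs. There are $q+1$ node-disjoint paths from $X$ to $Y$ through wires $1,\dots,q+1$ of the chosen branch. One of them avoids $S^*$; say that it runs from $x'$ to $y'$. Then
\[
h(y)\ \ge\ h(y')\ \ge\ h(x')+\frac{\ell}{(q+1)^2}\ \ge\ h(x)+\frac{\ell}{(r_v+1)^2}.
\]

Now follow the ports assigned to the edges of the path $v_1,\dots,v_d$. None of them is in $D$. The value of $h$ is at least $1$ at the first port. It grows by at least $1$ along each of the $d-1$ edges, and by at least $\ell/(r_{v_j}+1)^2$ across each interior metanode.
\end{proof}

If no two edges share a port, then $|E(D)|\le|S|$, and so an $(e,d)$-edge-depth-robust graph with $d\ge2$ becomes $(e,d)$-depth-robust. But the second term of~\eqref{eq:size} is then a large multiple of $m$. To get the right constant we must share ports. The next lemma says that, for a suitable assignment, a deleted port is worth barely more than one deleted edge.

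\newcommand{\sharingLemma}{For every $\theta\in(0,1)$ there is $\eta>0$ such that, for every DAG $G$ on $[n]$ and every $k\ge1$, some port assignment with $k_1=\dots=k_n=k$ has the following property. Let $T\subseteq[n]$, and let $D$ be a set of ports that contains at most $\eta k$ ports of $M_v$ for each $v\notin T$. Then there is a set $F$ of at most $(1+\theta)|D|+\theta n$ edges with $\depth(G-T-F)=\depth(G-T-E(D))$.}
\begin{lemma}\label{lem:share}
\sharingLemma
\end{lemma}

The full proof is in Appendix~\ref{app:missing}. Intuitively, we assign ports at random and compute depths from left to right, counting only the deleted edges that this computation examines. Each of them either costs the attacker a new port or happens to use a port that was already paid for. The second event has probability at most $2\eta$, which is small enough for a union bound over all runs of the computation.

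\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Put $\lambda=2(1+\theta)/(1-\theta)^4$, where $\theta\in(0,1)$ is so small that
\[
(1+3\theta)(\lambda+\theta)\le2+\eps .
\]
Implied constants below may depend on $\theta$ and $\Delta$, but not on the constant $c$, which we choose last.

Let $G$ be the graph of Corollary~\ref{cor:base}. Form $G'$ with $k_v=k=\ell=\lceil\beta\ln n\rceil$ and the assignment of Lemma~\ref{lem:share}. By~\eqref{eq:size} we can fix $\beta=\beta(\theta,\Delta)>0$ so that, for large $n$, the graph $G'$ has at most $(1+2\theta)n\ln n/(\Delta-1)$ nodes. Take the largest $n$ for which this bound is at most $N$, and pad $G'$ to $N$ nodes with isolated nodes. Then $(n\ln N)/N$ tends to $(\Delta-1)/(1+2\theta)$. Hence, for large $N$,
\begin{equation}\label{eq:n}
n\ell=\Theta(N)\qquad\text{and}\qquad \frac1n\le\frac{(1+3\theta)\ln N}{(\Delta-1)N}.
\end{equation}

Let $|S|\le e\le cN$ and put $s=e/n$, so that $s=O(c\ln n)$. Take $r_v$ and $D$ from Lemma~\ref{lem:reduce}, and let $T=\{v:r_v>s/\theta^2\}$. Since $\sum_vr_v\le sn$, we have $|T|\le\theta^2n$ and $|D|\le sn$. If $c$ is small, then $s/\theta^2\le\eta k$ and Lemma~\ref{lem:share} applies. It gives a set $F$ with $|F|\le((1+\theta)s+\theta)n$. By~\eqref{eq:key}, the graph $G-T-E(D)$ therefore has a path of length
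\[
d=\Omega\bigl(n\exp(-\lambda s)\bigr).
\]
If $c$ is small, then $d=\Omega(\sqrt n)$, and in particular $d\ge4$. The path avoids $T$, so Lemma~\ref{lem:reduce} gives
\[
\depth(G'-S)\ \ge\ \frac d2\cdot\frac{\ell}{(1+s/\theta^2)^2}\ =\ \Omega\bigl(N\exp(-(\lambda+\theta)s)\bigr),
\]
where we used $(1+s/\theta^2)^2=O(\exp(\theta s))$. By~\eqref{eq:n} and the choice of $\theta$,
\[
(\lambda+\theta)s\le\frac{(2+\eps)\,e\ln N}{(\Delta-1)N}.
\]
It remains to make $c$ smaller than the constant in the last $\Omega(\cdot)$.
\end{proof}

Part (b) of Theorems~\ref{thm:main} and~\ref{thm:edge} is a refinement of Valiant's argument. We prove it in Appendix~\ref{app:upper}.

\section{Harmonic Graphs}\label{sec:harmonic}

In this section we first show that a labeling with few values has inversions of large total weight. We then apply this to random graphs to prove Theorem~\ref{thm:key}, and to an explicit graph to prove Theorem~\ref{thm:explicit}.

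\subsection{Technical Ingredients}

Let $U\subseteq[n]$ and $f:U\to\mathbb Z$. A pair $u<v$ in $U$ is \emph{inverted} if $f(u)\ge f(v)$. Define
\[
w_f(u)=\sum_{v:\ \{u,v\}\text{ inverted}}\frac1{|u-v|},
\qquad
W(f)=\sum_{u<v\text{ inverted}}\frac1{v-u}=\frac12\sum_{u\in U}w_f(u).
\]

\subsubsection*{Random Search Trees}

The entries of an array that binary search finds correctly form an increasing sequence. This observation is the basis of the sortedness tester of Erg\"un et al.~\cite{EKKRV00}. We apply it to the random search tree of Seidel and Aragon~\cite{SA96}.

\begin{lemma}\label{lem:search}
If $f:[n]\to\mathbb Z$ takes $d$ distinct values, then $d\ge\sum_{u=1}^n\exp(-w_f(u))$.
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_n$ be independent and uniform in $[0,1]$. Call $v\ne u$ an \emph{ancestor} of $u$ if $X_v$ is the largest value on the closed interval between $u$ and $v$. Call $u$ \emph{found} if it forms an inverted pair with none of its ancestors.

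Suppose that $u<v$ are both found, and let $a$ maximize $X_a$ on $[u,v]$. If $a\ne u$, then $a$ is an ancestor of $u$, and so $f(u)<f(a)$. Likewise, if $a\ne v$, then $f(a)<f(v)$. In every case $f(u)<f(v)$. Hence at most $d$ nodes are found, and it suffices to show that $u$ is found with probability at least $\exp(-w_f(u))$.

The node $u+i$ is an ancestor of $u$ exactly when $X_{u+i}$ is the largest of $X_u,\dots,X_{u+i}$. The successive relative ranks in a uniformly random permutation are independent and uniform. So for $i=1,\dots,n-u$ these events are independent, with probabilities $1/(i+1)$. Let $R$ be the event that $u$ is inverted with no ancestor on its right. Then
\[
\Pr[R]=\prod_{i}\frac{i}{i+1}\ \ge\ \exp\Bigl(-\sum_i\frac1i\Bigr),
\]
where $i\ge1$ ranges over the values for which $\{u,u+i\}$ is inverted. The corresponding event $L$ on the left satisfies the corresponding bound.

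Given $X_u=x$, the events $L$ and $R$ are independent. Both conditional probabilities are nondecreasing in $x$, because raising $X_u$ can only remove ancestors of $u$. Two nondecreasing functions of one random variable have nonnegative covariance. Thus $\Pr[L\cap R]\ge\Pr[L]\Pr[R]\ge\exp(-w_f(u))$.
\end{proof}

By convexity, Lemma~\ref{lem:search} gives $W(f)\ge\frac n2\ln(n/d)$.

\subsubsection*{Good Nodes}

We also need this bound when some nodes have no label. For that we use the notion of a good node from~\cite{EGS75}.

\begin{lemma}\label{lem:label}
Let $\theta\in(0,1)$, and let $U\subseteq[n]$ satisfy $|U|\ge(1-\theta^2)n$. If $f:U\to\mathbb Z$ takes $d$ distinct values, then
\[
d\ \ge\ (1-\theta)^2\,n\,\exp\left(-\frac{2W(f)}{(1-\theta)^3n}\right).
\]
\end{lemma}

\begin{proof}
Call an interval $I\subseteq[n]$ \emph{sparse} if $|I\cap U|<(1-\theta)|I|$, and call $u\in U$ \emph{good} if it lies in no sparse interval. A sparse interval has $|I\cap U|\le\frac{1-\theta}{\theta}|I\setminus U|$. Take a minimal family of sparse intervals that covers the nodes of $U$ that are not good. By minimality it covers no point more than twice. So at most $2\frac{1-\theta}{\theta}\cdot\theta^2n$ nodes of $U$ fail to be good, and the number of good nodes is
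\[
g\ \ge\ \bigl(1-\theta^2-2\theta(1-\theta)\bigr)n=(1-\theta)^2n .
\]

Renumber $U$ as $1,\dots,|U|$, keeping the order. Let $u$ be good and let $v\in U\setminus\{u\}$. Their new distance is $|I\cap U|$, where $I$ is the interval from $u$ to $v$ that includes $u$ and excludes $v$. This interval is not sparse, so the new distance is at least $(1-\theta)|u-v|$. Apply Lemma~\ref{lem:search} to the renumbered labeling, keep only the good terms, and use convexity:
\[
d\ \ge\sum_{u\text{ good}}\exp\left(-\frac{w_f(u)}{1-\theta}\right)\ \ge\ g\exp\left(-\frac{2W(f)}{(1-\theta)g}\right).
\]
The last expression increases with $g$, which proves the lemma.
\end{proof}

\subsection{Random Harmonic Graphs}

Random edges with probability proportional to $1/(v-u)$ appear in DRSample~\cite{ABH17}. Cs\'oka and Grabowski~\cite{CG20} also studied such graphs through their depth labelings. They combined an entropy estimate with a count of labelings to obtain depth $n^\delta$, for a small constant $\delta$, after a linear number of deletions. We avoid counting labelings. Once we know how many edges the attacker deletes at each node, the attacker's best labeling is a greedy one, and we can expose it one node at a time.

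\begin{proof}[Proof of Theorem~\ref{thm:key}]
Fix $U\subseteq[n]$ and a vector $\mathbf q=(q_v)_{v\in U}$ of nonnegative integers with sum $|\mathbf q|$. Define $f=f_{U,\mathbf q}$ on $U$ from left to right, as follows. Put
\[
A_{v,t}=\{u\in U: u<v,\ f(u)\ge t\},
\]
and let $f(v)$ be the least integer $t\ge1$ such that at most $q_v$ edges of $G$ go from $A_{v,t}$ to $v$.

\begin{claim}\label{cl:weight}
There is a constant $K_\theta$ such that, with probability at least $1-2^{-n}$, all pairs $(U,\mathbf q)$ satisfy
\[
2W(f_{U,\mathbf q})\le\frac{2|\mathbf q|+K_\theta n}{(1-\theta)p}.
\]
\end{claim}
\begin{proof}
Let $y=\exp(-\theta/(1-\theta))$. Then $y<1-\theta$, and we fix $z$ with $y<z<1-\theta$. For a fixed pair $(U,\mathbf q)$ we have $W(f)=\sum_{v\in U}W_v$, where $W_v=\sum_{u\in A_{v,f(v)}}1/(v-u)$.

Condition on the trials of all nodes before $v$. This determines every $W_u$ with $u<v$, and the nested sets $A_{v,1}\supseteq A_{v,2}\supseteq\cdots$, which are eventually empty. Given $x>0$, let $t$ be the largest index with $p\sum_{u\in A_{v,t}}1/(v-u)\ge x$. If there is no such index, then $pW_v<x$. Otherwise let $Z$ be the number of edges from $A_{v,t}$ to $v$. It is a sum of independent Bernoulli variables, and $\E[Z]\ge x$. If $pW_v\ge x$, then $f(v)\le t$, and hence $Z\le q_v$. Therefore
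\[
\Pr[pW_v\ge x]\ \le\ z^{-q_v}\,\E[z^Z]\ \le\ z^{-q_v}\exp(-(1-z)x).
\]
Integrating this tail bound, still under the conditioning, gives
\[
\E[\exp(\theta pW_v)]\ \le\ 1+\frac{\theta z^{-q_v}}{1-z-\theta}\ \le\ a\,z^{-q_v},
\qquad\text{where } a=\frac{1-z}{1-z-\theta}.
\]
Applying this to each $v\in U$ in turn yields the unconditional bound $\E[\exp(\theta pW(f))]\le a^{|U|}z^{-|\mathbf q|}$. Summing over all pairs,
\[
\E\Bigl[\sum_{U,\mathbf q}y^{|\mathbf q|}\exp\bigl(\theta pW(f_{U,\mathbf q})\bigr)\Bigr]\ \le\ \sum_U\left(\frac{a}{1-y/z}\right)^{|U|}=b^n,
\qquad\text{where } b=1+\frac a{1-y/z}.
\]
By Markov's inequality, with probability at least $1-2^{-n}$ the sum, and hence each of its terms, is at most $(2b)^n$. Taking logarithms gives $pW(f_{U,\mathbf q})\le|\mathbf q|/(1-\theta)+n\ln(2b)/\theta$. The claim follows with $K_\theta=2\ln(2b)/\theta$.
\end{proof}

Suppose that the event of Claim~\ref{cl:weight} holds, and let $T$ and $F$ be given. Put $U=[n]\setminus T$, and let $q_v$ be the number of edges of $F$ that enter $v$, so that $|\mathbf q|\le|F|$. Let $h(v)$ be the largest length of a path ending at $v$ in $G-T-F$.

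We show by induction that $f=f_{U,\mathbf q}$ satisfies $f(v)\le h(v)$. If $(u,v)$ is an edge with $u\in A_{v,h(v)}$, then $h(u)\ge f(u)\ge h(v)$, so this edge lies in $F$. Thus there are at most $q_v$ such edges, and $f(v)\le h(v)$ by the definition of $f$.

It follows that $f$ takes at most $\depth(G-T-F)$ values. Lemma~\ref{lem:label} and Claim~\ref{cl:weight} now give~\eqref{eq:key}.
\end{proof}

\subsection{Constructing Explicit Graphs}

In place of a random edge for the pair $u<v$, we can use a fixed route of at most two edges. The following graph is a version, with overlapping intervals, of the standard way to shortcut a path to two hops.

\begin{construction}[$H_n$]
The node set is $[n]$. For each integer $0\le j\le\log n$, add an edge $(u,v)$ of \emph{level $j$} whenever $0<v-u<2^{j+1}$ and $2^j$ divides $u$ or $v$. Edges of different levels are distinct.
\end{construction}

Each level has at most $4n$ edges, so $H_n$ has $O(n\log n)$ edges.

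\begin{lemma}\label{lem:hub}
Let $U\subseteq[n]$ with $|U|\ge n/2$, and let $F$ be a set of edges of $H_n$. Then some path in $H_n-F$ contains at least $\frac n{16}\exp(-256|F|/n)$ nodes of $U$.
\end{lemma}

\begin{proof}
For $v\in U$, let $f(v)$ be the largest number of nodes of $U$ on a path ending at $v$ in $H_n-F$. Consider a pair $u<v$ in $U$ with $2^j\le v-u<2^{j+1}$. Let $x$ be the least multiple of $2^j$ above $u$, so that $u<x\le v$. The \emph{route} of the pair consists of the level $j$ edges $(u,x)$ and $(x,v)$, where the second is omitted if $x=v$.

If the route avoids $F$, then $f(u)<f(v)$. So the route of every inverted pair meets $F$. An edge of level $j$ is the first edge of at most $2^j$ routes and the second edge of at most $2^j$ routes. Each of these pairs contributes at most $2^{-j}$ to $W(f)$. Hence $W(f)\le2|F|$, and Lemma~\ref{lem:label} with $\theta=3/4$ completes the proof.
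\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Apply Construction~\ref{con:reduce} to $H_n$ with $\Delta=2$ and $\ell=\lceil\log n\rceil$. Let $k_v$ be the larger of the indegree and the outdegree of $v$, and let no two edges share a port. By~\eqref{eq:size} the result $G'$ has at most $C_0n\log n$ nodes, for an absolute constant $C_0$. Take the largest $n$ for which this bound is at most $N$, and pad with isolated nodes. Then $n\ell=\Theta(N)$ and $n=\Theta(N/\log N)$.

Let $|S|\le e\le N/2$ and put $s=e/n=\Theta(e\log N/N)$. Take $r_v$ and $D$ from Lemma~\ref{lem:reduce}. Then $|E(D)|\le sn$, and the set $U=\{v:r_v\le2s\}$ has at least $n/2$ elements. By Lemma~\ref{lem:hub}, some path in $H_n-E(D)$ contains at least $d=\frac n{16}\exp(-256s)$ nodes of $U$.

If $d\ge4$, then at least $d/2$ of these nodes are interior to the path, and Lemma~\ref{lem:reduce} gives
\[
\depth(G'-S)\ \ge\ \frac d2\cdot\frac{\ell}{(2s+1)^2}\ \ge\ \frac{n\ell}{32}\exp(-260s)\ \ge\ cN^{1-Ce/N}
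\]
for suitable constants $c\le1$ and $C$. If $d<4$, then $s=\Omega(\log n)$, and so $e=\Omega(N)$. For large $C$ the required depth is then at most $1$, and any surviving node provides it.
\end{proof}

This single family improves on the guarantee of the reduction in~\cite{BC21}, whichever graph that reduction is applied to.

\begin{corollary}[of Theorem~\ref{thm:explicit}]
Suppose that some DAG with $n$ nodes and $m\ge n$ edges is $(e,d)$-edge-depth-robust, where $e\le m$. Then an explicit indegree two DAG with $O(m)$ nodes, depending only on $m$, is $\bigl(e,\ d\,(m/n)^{1-e/m}\bigr)$-depth-robust.
\end{corollary}
\begin{proof}
Take $N=Am$ for a large integer constant $A\ge\max\{2C,16/c^2\}$. Then
\[
cN^{1-Ce/N}\ \ge\ cN^{1-e/(2m)}\ \ge\ c\sqrt A\,m^{1-e/m}\ \ge\ 4m^{1-e/m},
\]
which is at least $d(m/n)^{1-e/m}$ by~\eqref{eq:valiant}.
\end{proof}

\section{Applications of Harmonic Graphs}\label{sec:apps}

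Theorem~\ref{thm:key} holds at every rate $p$, so it also applies to the sparse random graphs that are used in iMHFs. We treat these first, and then turn to pebbling.

\subsection{Depth-Robustness of DRSample}

Fix $\kappa\in(0,1]$, and let $1\le\delta\le\log N$ be an integer. Consider a random DAG $G$ on $[N]$ that contains every edge $(v-1,v)$, and in which each $v\ge3$ draws $\delta$ further parents. We assume that all draws are independent, and that a draw for $v$ equals $u$ with probability at least $\kappa/((v-u)\log N)$ for each $u\le v-2$. DRSample~\cite{ABH17} has this form, with $\delta=1$ and an absolute constant $\kappa$.

Following~\cite{ABH17}, we call $G$ \emph{$(e,d,b)$-block-depth-robust} if a path of length $d$ survives the deletion of any $e$ or fewer intervals of at most $b$ nodes each.

\begin{theorem}\label{thm:drs}
There are constants $c,C>0$, depending only on $\kappa$, such that for large $N$ the following hold with probability $1-2^{-\Omega(N/\log N)}$.
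\begin{enumerate}[(a)]
\item For every integer $1\le b\le\log N$, the graph $G$ is $\bigl(\frac N{4b},\ cN^{1-C/(\delta b)},\ b\bigr)$-block-depth-robust.
\item For every $e\le N/2$, the graph $G$ is $\bigl(e,\ cN^{1-Ce/(\delta N)}\bigr)$-depth-robust.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the metagraph of~\cite{ABP17,ABH17}. Fix $b$, and put $n=\lfloor N/b\rfloor$ and $a=\lceil b/3\rceil$. Split $[nb]$ into $n$ consecutive blocks of $b$ nodes. Define a DAG $G_b$ on $[n]$ as follows: for $i<j$, it has one edge $(i,j)$ for each path edge or draw that goes from the last $a$ nodes of block $i$ to the first $a$ nodes of block $j$.

Regard the path edges as deterministic trials. For all $u<v$, the expected number of trials that yield $(u,v)$ is then at least $\kappa\delta/((v-u)\log N)$. Nodes in blocks $i<j$ are at distance at most $2(j-i)b$, and $a^2\ge b^2/9$. So $G_b$ is harmonic with rate $p=\kappa\delta b/(18\log N)$. Apply Theorem~\ref{thm:key} with $\theta=3/4$, and take a union bound over $b\le\log N$.

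Let $S\subseteq[N]$ meet at most $N/(2b)$ blocks, and let $T$ be the set of those blocks. For large $N$ we have $|T|\le9n/16$. Hence $G_b-T$ has a path of length at least $\frac n{16}\exp(-256K_{3/4}/p)$. This lifts to a path in $G-S$ that visits positions $a,\dots,b-a+1$ of each block along the way, which is at least $b/3$ nodes per block. Thus
\[
\depth(G-S)\ \ge\ \tfrac1{50}\,N^{1-C'/(\delta b)}
\]
for a constant $C'=C'(\kappa)$.

An interval of at most $b$ nodes meets at most two blocks, which proves (a). Part (b) is trivial for $e=0$. For $e>0$ take $b=\lfloor\min\{N/(2e),\log N\}\rfloor\ge1$. Then $e\le N/(2b)$ and $1/b\le4e/N+2/\log N$, so the displayed bound gives (b).
\end{proof}

By~\eqref{eq:valiant}, part (b) is optimal up to the values of $c$ and $C$ for every $\delta$ from $1$ to $\log N$. Taking $b=\lceil2C\log N/\log\log N\rceil$ in part (a) gives the following.

\begin{corollary}
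With high probability, DRSample is $(e,d,b)$-block-depth-robust with
\[
e=\Omega\left(\frac{N\log\log N}{\log N}\right),\qquad d=\Omega\left(\frac N{\sqrt{\log N}}\right),\qquad b=\Theta\left(\frac{\log N}{\log\log N}\right).
\]
\end{corollary}

Block-depth-robustness of this kind was conjectured for DRSample in~\cite{BHK19}, in the analysis of its combination with a bit-reversal graph.

\subsection{Optimal Cumulative Pebbling Complexity}

A \emph{parallel pebbling} of a DAG is a sequence of node sets $P_0=\emptyset,P_1,P_2,\dots$ such that every node in $P_t\setminus P_{t-1}$ has all its parents in $P_{t-1}$, and every sink lies in some $P_t$. The \emph{cumulative pebbling complexity} $\mathrm{cc}(G)$ is the least possible value of $\sum_t|P_t|$. It governs the amortized memory cost of the iMHF defined by $G$ in the parallel random oracle model~\cite{AS15}. Alwen and Blocki~\cite{AB16} proved that $\mathrm{cc}(G)=O(N^2\log\log N/\log N)$ for every constant indegree DAG on $N$ nodes.

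To match this we use the superconcentrator overlay of Blocki et al.~\cite{BHK19}. Given a DAG $G$ on $[N]$, let $G^+$ consist of $G$, a copy of $SC_N$ and a path $z_1,\dots,z_N$. For each $i$, add an edge from node $i$ of $G$ to input $i$, and an edge from output $i$ to $z_i$. The next lemma is a form of their bound, and we include a proof in Appendix~\ref{app:missing}.

\newcommand{\overlayLemma}{If a DAG $G$ on $[N]$ is $(2k,k)$-depth-robust for an integer $k\ge1$, then $\mathrm{cc}(G^+)\ge kN/4$.}
\begin{lemma}[\cite{BHK19}]\label{lem:overlay}
\overlayLemma
\end{lemma}

\begin{corollary}[of Theorem~\ref{thm:explicit}]
There are explicit DAGs with $O(N)$ nodes, indegree two and cumulative pebbling complexity $\Omega(N^2\log\log N/\log N)$.
\end{corollary}
\begin{proof}
Take $i=\frac12\log\log N$ in Theorem~\ref{thm:explicit}. The graph $G$ is $(e,\,cN/\sqrt{\log N})$-depth-robust for $e=N\log\log N/(2C\log N)$. For large $N$ it is therefore $(2k,k)$-depth-robust with $k=\lfloor e/2\rfloor$. The graph $G^+$ has $O(N)$ nodes and indegree two, and Lemma~\ref{lem:overlay} applies.
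\end{proof}

\appendix

\section{Sharp Depth Reduction}\label{app:upper}

Valiant~\cite{Val77} classifies each edge by the first digit in which the depths of its endpoints differ, and deletes whole classes. We make two changes. In a large base it is enough to delete about half of a class. Also, after a random shift, the edges between consecutive depths cost almost nothing.

Let $h(v)$ be the largest length of a path ending at $v$. Call an edge $(u,v)$ \emph{tight} if $h(v)=h(u)+1$.

\begin{lemma}\label{lem:upper}
Let $G$ be a DAG with $N\ge2$ nodes, $m_0$ tight edges and $m_1$ other edges. For every integer $r\ge2$ and every real $x\in[0,1]$ there is a set $F$ of edges with
\[
|F|\le\frac{1+1/r}{2}\,x\left(m_1+\frac{m_0}r\right)
\qquad\text{and}\qquad
\depth(G-F)\le r^{3r}N^{1-(1-1/r)x}.
\]
\end{lemma}

\begin{proof}
Put $B=r^r$, $L=\lceil\log_BN\rceil$ and $t=\lfloor xL\rfloor$. Choose independently and uniformly a shift $\sigma\in\{0,\dots,B^L-1\}$, a set $J\subseteq\{1,\dots,L\}$ of size $t$, and a function $\phi:\{0,\dots,B-1\}\to[r]$.

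Write $h(v)+\sigma<B^{L+1}$ in base $B$, with digits in positions $L,\dots,0$. Apply $\phi$ to the digits whose positions lie in $J$, and call the result the \emph{string} of $v$. Let $F$ be the set of edges along which the string does not strictly increase in lexicographic order. Counting strings, and using $t\ge xL-1$ and $B^L\le BN$, we get
\[
\depth(G-F)\ \le\ B^{L+1-t}r^t\ =\ B^{L+1-(1-1/r)t}\ \le\ B^3N^{1-(1-1/r)x}.
\]

The \emph{class} of an edge $(u,v)$ is the highest position at which $h(u)+\sigma$ and $h(v)+\sigma$ differ. Let $a<a'$ be their digits in that position. The edge can lie in $F$ only if its class is in $J$ and $\phi(a)\ge\phi(a')$. Given $\sigma$, this has probability at most $x(1+1/r)/2$, and it has probability zero if the class is $0$. A tight edge has nonzero class only if the last digit of $h(u)+\sigma$ is $B-1$, which has probability $1/B\le1/r$. So $\E[|F|]$ satisfies the stated bound, and hence some outcome does.
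\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}(b) and~\ref{thm:edge}(b)]
Choose $r\ge2$ with $2(1-1/r)/(1+1/r)^2\ge2-\eps$, and let $c<r^{-3r}$. For Theorem~\ref{thm:edge}(b), apply Lemma~\ref{lem:upper} with $x=2e/((1+1/r)m)\le1$. Then $|F|\le e$ and $(1-1/r)x\ge(2-\eps)e/m$.

For Theorem~\ref{thm:main}(b), observe that every node other than a source has a tight incoming edge. Hence
\[
m_1+m_0/r\ \le\ (\Delta-1+1/r)N\ \le\ (1+1/r)(\Delta-1)N.
\]
Apply Lemma~\ref{lem:upper} with $x=2e/((1+1/r)^2(\Delta-1)N)\le1$. Then $|F|\le e$ and $(1-1/r)x\ge(2-\eps)e/((\Delta-1)N)$. Now delete one endpoint of each edge in $F$.
\end{proof}

\section{Missing Proofs}\label{app:missing}

\begin{reminder}{Lemma~\ref{lem:share}}
\sharingLemma
\end{reminder}

\begin{proof}[Proof of Lemma~\ref{lem:share}]
Let $\eta=50^{-1/\theta}/6$. Give each edge a uniformly random output and a uniformly random input, all independently.

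We describe a procedure that takes a set $T\subseteq[n]$ and a word over the four letters \textsf{keep}, \textsf{out}, \textsf{in}, \textsf{free}. At the start no port is marked. The procedure visits the nodes $v\notin T$ in increasing order and gives each a label $f(v)$. At $v$ it lists the edges $(u,v)$ with $u\notin T$ in order of decreasing $f(u)$, breaking ties by a fixed rule. It goes through this list and reads one letter for each edge $(u,v)$.
\begin{itemize}
\item On \textsf{keep}, it sets $f(v)=f(u)+1$ and moves on to the next node.
\item On \textsf{out} or \textsf{in}, it discards the edge and marks the edge's output or input, respectively. It fails if some metanode now has more than $\eta k$ marked ports.
\item On \textsf{free}, it discards the edge. It fails unless one of the edge's two ports is already marked.
\end{itemize}
If the list runs out, it sets $f(v)=1$. The pair consisting of $T$ and the word is \emph{valid} if the procedure finishes without failing, having read exactly the whole word.

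Fix a pair whose word has $x$ letters \textsf{out} or \textsf{in}, and $y$ letters \textsf{free}. Up to a failure, the sequence of examined edges is determined by the pair, and no edge is examined twice. So when an edge is examined, its ports are independent of everything that the procedure has done so far. Each \textsf{free} step therefore succeeds with conditional probability at most $2\eta$, and the pair is valid with probability at most $(2\eta)^y$.

Call the pair \emph{bad} if its word has at most $n$ letters \textsf{keep} and $y>\theta(n+x)$. In that case $n\le y/\theta$, and the word has length at most $n+x+y\le2y/\theta$. For a given $y\ge1$ there are thus at most $2^{y/\theta}5^{2y/\theta}=50^{y/\theta}$ bad pairs. The probability that some bad pair is valid is at most
\[
\sum_{y\ge1}50^{y/\theta}(2\eta)^y=\sum_{y\ge1}3^{-y}<1.
\]
Fix an assignment for which no bad pair is valid.

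Now let $T$ and $D$ be as in the statement. We run the procedure and choose the letters as we go. For an edge outside $E(D)$ we choose \textsf{keep}. For an edge in $E(D)$ we choose \textsf{free} if one of its ports is marked, and otherwise we mark one of its ports that lies in $D$. Only ports in $D$ that belong to metanodes $M_v$ with $v\notin T$ are marked, each at most once. So the run does not fail, and $x\le|D|$. The resulting pair is valid and has at most $n$ letters \textsf{keep}, so $y\le\theta(n+x)$. The set $F$ of discarded edges therefore satisfies
\[
|F|=x+y\le(1+\theta)|D|+\theta n.
\]

Finally, consider the list of a node $v\notin T$. In both $G-T-F$ and $G-T-E(D)$, the first edge of the list that is present is the kept edge. If no edge was kept, then no edge of the list is present in either graph. By induction on $v$, the label $f(v)$ is the largest length of a path ending at $v$ in each of the two graphs. Hence their depths are equal.
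\end{proof}

\begin{reminder}{Lemma~\ref{lem:overlay}}
\overlayLemma
\end{reminder}

\begin{proof}[Proof of Lemma~\ref{lem:overlay}]
The hypothesis implies $2k<N$. Fix a pebbling of $G^+$. Let $t_i$ be the first round in which $z_i$ has a pebble, and let $t_0=0$, so that $t_0<t_1<\dots<t_N$. We show that the rounds in $(t_i,t_{i+2k}]$ cost at least $k^2$ whenever $i+2k\le N$. The total cost is then at least $k^2\lfloor N/(2k)\rfloor\ge kN/4$.

If $|P_{t_j}|\ge k$ for all $i<j\le i+k$, we are done. Otherwise fix such a $j$ with $|P_{t_j}|<k$. Let $A$ be the set of nodes of $G$ from which every path to $\{z_{j+1},\dots,z_{j+k}\}$ meets $P_{t_j}$. Any $k$ nodes of $G$ are joined to this set by $k$ disjoint paths, so $|A|<k$.

Every node of $G-A$ starts a path that has no pebble in round $t_j$ and whose last node is pebbled during $R=(t_j,t_{j+k}]$. Going backwards along that path, we see that every node of $G-A$ is pebbled during $R$.

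We finish with the averaging argument of~\cite{ABP17}. For a residue $\rho$ modulo $k$, let $B_\rho$ be the union of the sets $P_t$ with $t\in R$ and $t\equiv\rho$. Suppose that $|B_\rho|\le k$. Then $G-A-B_\rho$ has a path of length $k$, and its last node has a pebble in some round $t'\in R$. The path has no pebble in round $t_j$, nor in any round of $R$ congruent to $\rho$. So it has no pebble in some round $t''$ with $t'-k<t''\le t'$. This is impossible, since reaching the end of an unpebbled path of length $k$ takes at least $k$ rounds. Hence $|B_\rho|>k$ for every $\rho$, and $\sum_{t\in R}|P_t|\ge\sum_\rho|B_\rho|>k^2$.
\end{proof}

\end{document}
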